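\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\D{\mathsf{D}}
\def\diag{\operatorname{diag}}
\def\End{\operatorname{End}}
\def\Int{\operatorname{int}}

\begin{document}
\title{Stable wandering domains for non-Archimedean maps of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
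We give open sets of endomorphisms of the projective plane over $\C_p$, containing polynomial maps with rational coefficients, in which every map has a wandering Fatou component and infinitely many attracting cycles.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to decide whether wandering domains in non-Archimedean dynamics can survive arbitrary small perturbations of the map. We show that in two variables they can.

Let $K$ be an algebraically closed field, complete for a non-trivial non-Archimedean absolute value, such as $\C_p$. An endomorphism $f$ of projective space acts on the associated Berkovich space, and its \emph{Fatou set} is the locus where the iterates are normal in the sense of~\cite{RV}. A component $U$ of the Fatou set is \emph{wandering} if the sets $f^{\circ n}(U)$ lie in pairwise distinct components. It is \emph{trivial} if it contains a point whose orbit converges to a cycle of the Berkovich space. Trivial wandering domains are common when the residue field is not algebraic over a finite field~\cite{Ben05}. Our concern is with the non-trivial ones.

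Benedetto~\cite{Ben02} found the first wandering domains of polynomials over $\C_p$. His method was extended to nearby families by Fern\'andez~\cite{Fer} and refined by Rivera-Letelier~\cite{RL}. Esparza-Amador and Kiwi~\cite{EK} adapted it to obtain oscillating wandering domains of transcendental entire maps, for a dense set of parameters in their families. These constructions rely on a wild critical point, and they reach the desired map after infinitely many adjustments of the parameter. The complex examples in two variables of Astorg, Buff, Dujardin, Peters and Raissy~\cite{ABDPR} and of Berger and Biebler~\cite{BB} also depend on a fine choice of parameters.

For rational maps of one variable there are theorems that explain this fragility. If $p$ is odd, every non-empty open set of rational maps of a given degree over $\C_p$ contains a map defined over $\overline{\Q}_p$ whose critical points are simple. By Benedetto's theorem~\cite{Ben00}, such a map has no wandering domain. Moreover, Trucco~\cite{Tru} proved that tame polynomials, over $\C_p$ or over the completed field of Puiseux series, have only trivial wandering domains.

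Neither phenomenon extends to the plane. Denote by $\End_d$ the space of endomorphisms of $\P^2$ of degree $d$ over $K$, with the topology given by the absolute value on coefficients.

\begin{introtheorem}\label{thr:A}
Suppose that the characteristic of $K$ is not $2$, and let $K_0\subset K$ be a subfield on which the absolute value is non-trivial. For every sufficiently large $d$ there exist an open bidisk $W$ and an open set $\cU\subset\End_d$, containing a polynomial map with coefficients in $K_0$, such that for all $f\in\cU$:
\begin{enumerate}
\item $W$ is contained in a non-trivial wandering Fatou component of $f$;
\item $f$ has infinitely many attracting cycles.
\end{enumerate}
\end{introtheorem}

The theorem covers $\C_p$ for every prime, including $p=2$. It also covers residue characteristic zero, where there is no wild ramification. By the discussion above, two is the least possible dimension for (1) over $\C_p$ when $p$ is odd. Since no limit of parameters is taken, we obtain examples over $\Q$, and many of them:

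\begin{introcorollary}\label{cor:B}
Let $p$ be a prime and let $d$ be sufficiently large. When ordered by height, a positive proportion of the endomorphisms of $\P^2$ of degree $d$ defined over $\Q$ have a wandering Fatou component and infinitely many attracting cycles over $\C_p$.
\end{introcorollary}

Our wandering domains have bounded orbit, and the degrees involved are very large. We obtain no information on the analogous question in one variable over $\C_2$.

The proof replaces the successive adjustments of the parameter by a mechanism inside the map. We build a piecewise affine map that reproduces itself at a smaller scale. The orbits that realize the small copy pass through each piece several times, with weights arranged so that the errors caused by a perturbation cancel. The resulting renormalization operator leaves a whole neighborhood of the map invariant. Several of the ideas come from other subjects. Piecewise affine maps of the plane were used as machines by Moore~\cite{Moo}. Robustness through self-simulation is due to G\'acs~\cite{Gac}; see also Durand, Romashchenko and Shen~\cite{DRS}. Cancelling errors by repeating an operation with changes of sign, level after level, is the principle of concatenated dynamical decoupling~\cite{KL}.

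\medskip
The paper is organized as follows. Section~\ref{s:prelim} fixes notation and collects some general tools. In Section~\ref{s:itin} we introduce self-similar systems and their renormalization, state Lemmas~\ref{l:model}, \ref{l:stability} and~\ref{l:realization}, and deduce Theorem~\ref{thr:A} from them. These three lemmas are proved in Sections~\ref{s:model}, \ref{s:stability} and~\ref{s:realization}, respectively.

\section{Preliminaries}\label{s:prelim}

From now on $K$ and $K_0$ are as in Theorem~\ref{thr:A}.

\subsection{Berkovich space}
We write $\overline D(a,r)$ for a closed disk. A \emph{box} is a product of two closed disks with radii in $|K^\times|$, regarded as a subset of the Berkovich plane. Vectors carry the maximum norm, and analytic maps on a box carry the supremum norm. Let $u$ be analytic on a box $Q$ whose smaller radius is $r$. A displacement of size $\delta\le r$ keeps a point in $Q$ and changes the value of $u$ by at most $\delta\|u\|/r$. A matrix is \emph{monomial} if it is invertible and is either diagonal or antidiagonal.

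\subsection{Fatou sets}
A point of $\P^2_{an}$ lies in the Fatou set of $f$ if it has a neighborhood on which every sequence of iterates has a subsequence converging pointwise to a continuous map. We use the following Montel theorem of Rodr\'iguez V\'azquez~\cite[Theorem~A]{RV}: every sequence of analytic maps from a good, reduced, $\sigma$-compact, boundaryless analytic space to a strictly affinoid space has a subsequence converging pointwise to a continuous map. Every point of $\P^2_{an}$ has arbitrarily small connected open neighborhoods of this kind~\cite[\S2]{RV}. An endomorphism of $\P^2$ is finite and flat, hence an open map of $\P^2_{an}$ \cite[Proposition~3.2.7]{Ber}.

\begin{proposition}\label{p:fatou}
Let $V$ be a bounded open subset of the Berkovich plane, and let $N\subset\P^2_{an}$ be a closed set disjoint from $\overline V$. Suppose that $f(\P^2_{an}\setminus V)\subset N$, and let $\cK$ be the set of points whose orbit stays in $V$. Then every connected component of $\Int\cK$ is a Fatou component, and $f$ maps it into a component of $\Int\cK$.
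\end{proposition}

\begin{proof}
By the Montel theorem, $\Int\cK$ lies in the Fatou set. Every orbit either stays in $V$ or eventually stays in $N$. Thus a continuous limit of iterates on a connected open set takes values in $\overline V\sqcup N$, and hence in only one of these two sets. It follows that each Fatou component is contained in $\cK$ or disjoint from it. The last assertion holds because $f$ is open.
\end{proof}

\subsection{Two elementary lemmas}

\begin{lemma}\label{l:runge}
Let $D_0,\dots,D_n$ be pairwise disjoint closed disks with centers $a_i\in K_0$, and let $\varepsilon>0$. There exists $\chi\in K_0[z]$ with $|\chi-1|<\varepsilon$ on $D_0$ and $|\chi|<\varepsilon$ on the other disks.
\end{lemma}

\begin{proof}
Number the disks so that $|a_i-a_0|$ is non-decreasing, and let $\ell_i=(z-a_i)/(a_0-a_i)$. Then $|\ell_i-1|<1$ on $D_0$, and on $D_i$ we have $|\ell_i|<1$ and $|\ell_j|\le1$ for $j>i$. Choosing $k_1,k_2,\dots$ successively large enough, $\chi=\prod\ell_i^{k_i}$ works for some $\varepsilon<1$. Replacing $\chi$ by $3\chi^2-2\chi^3$ replaces $\varepsilon$ by $\varepsilon^2$.
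\end{proof}

An operator $\cL$ is \emph{power-bounded} if $\sup_n\|\cL^n\|<\infty$.

\begin{lemma}\label{l:triangular}
A bounded block triangular operator on a finite direct sum of non-Archimedean Banach spaces is power-bounded if its diagonal blocks are.
\end{lemma}

\begin{proof}
By induction we may assume that there are two diagonal blocks $\cL_1,\cL_2$ and one further block $M$. The corresponding block of the $n$-th power is $\sum_i\cL_1^iM\cL_2^{n-1-i}$, which is bounded by the ultrametric inequality.
\end{proof}

\section{Self-similar itineraries}\label{s:itin}

\subsection{Symbolic dynamics}
A \emph{system} $F$ consists of finitely many \emph{states}, each with its own copy of the plane, and finitely many \emph{pieces}. A piece $e$ has a source state $q(e)$, a target state $q'(e)$, a box $Q_e$ in the plane of $q(e)$, and an affine map $F_e$ from $Q_e$ to the plane of $q'(e)$. The linear part $L_e$ of $F_e$ is monomial. We require that the boxes in any one state have pairwise disjoint projections to one of the two axes. The system is \emph{defined over $K_0$} if the maps and the centers of the boxes are.

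A \emph{path} is a word $\gamma=e_1\cdots e_n$ in the pieces with $q'(e_i)=q(e_{i+1})$. A set \emph{follows} $\gamma$ if its successive images lie in $Q_{e_1},\dots,Q_{e_n}$. We then write $F_\gamma=F_{e_n}\circ\dots\circ F_{e_1}$.

\begin{definition}
Let $0<|\theta|<1$. A system is \emph{self-similar} with ratio $\theta$ if we are given:
\begin{itemize}
\item for each state $q$, an affine map $\psi_q$ from its plane to the plane of some state, whose linear part is monomial with determinant $\pm\theta^2$;
\item for each piece $e$, a path $\omega(e)$ of length at least $2$ that is followed by $\psi_{q(e)}(Q_e)$ and satisfies
\begin{equation}\label{eq:selfsimilar}
F_{\omega(e)}\circ\psi_{q(e)}=\psi_{q'(e)}\circ F_e .
\end{equation}
\end{itemize}
\end{definition}

We extend $\omega$ to paths by concatenation.

\subsection{Renormalization}
Let $E$ be the Banach space of families $X=(X_e)$, where $X_e$ is an analytic vector field on $Q_e$. Each $X\in E$ defines perturbed maps
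\[
F^X_e(z)=F_e(z)+L_eX_e(z).
\]
Suppose that $F$ is self-similar. Choose bounded linear maps $o_q:E\to K^2$, called a \emph{centering}, and put $\psi^X_q=\psi_q+o_q(X)$. If $X$ is small, then $\psi^X_{q(e)}(Q_e)=\psi_{q(e)}(Q_e)$, and this box still follows $\omega(e)$ under $F^X$. Hence we may define the \emph{renormalization} $\cR X\in E$ by
\begin{equation}\label{eq:renorm}
F^X_{\omega(e)}\circ\psi^X_{q(e)}=\psi^X_{q'(e)}\circ F^{\cR X}_e .
\end{equation}
If a set follows a path $\gamma$ under $F^{\cR X}$, then its image by $\psi^X$ follows $\omega(\gamma)$ under $F^X$.

\subsection{Outline of the Proof}
The first lemma provides the model. It has a piece that maps a box onto its own small copy. That box will be the wandering one.

\begin{lemma}[Self-similarity]\label{l:model}
There is a self-similar system $F$, defined over $K_0$, with the following properties.
\begin{enumerate}
\item[(a)] Some piece $e_0$ satisfies $F_{e_0}=\psi_{q(e_0)}$.
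\item[(b)] Some box $Z$ follows a path $\Gamma$ such that $F_\Gamma(Z)\subset Z$ and $F_\Gamma$ has linear part $\theta I$.
\item[(c)] If the sequence of states along an infinite concatenation of paths $\omega(e)$ is eventually periodic, then so is the sequence of linear parts.
\end{enumerate}
\end{lemma}

Renormalization magnifies by $\theta^{-1}$, so one would expect it to expand some perturbations. The model is designed so that it does not.

\begin{lemma}[Stability]\label{l:stability}
The system of Lemma~\ref{l:model} can be chosen, together with a centering, so that $0\in E$ has arbitrarily small neighborhoods $\mathcal B$ with $\cR(\mathcal B)\subset\mathcal B$.
\end{lemma}

It remains to pass from a system to an endomorphism.

\begin{lemma}[Realization]\label{l:realization}
Let $F$ be a system defined over $K_0$ and let $\varepsilon>0$. We can identify the planes of the states with $K^2$, by translations, and find sets $V$, $N$ and pairwise disjoint compact sets $C_q$ with
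\[
Q_e\subset V\cap C_{q(e)},\qquad V\subset\bigcup_qC_q,
\]
so that the following holds. For every large $d$ there is an open set $\cU\subset\End_d$, containing a polynomial map over $K_0$, such that each $f\in\cU$ satisfies the hypotheses of Proposition~\ref{p:fatou} and restricts on the boxes to some $F^X$ with $\|X\|<\varepsilon$.
\end{lemma}

We now deduce a more precise form of Theorem~\ref{thr:A}.

\begin{theorem}\label{thr:main}
Let $F$ be given by Lemmas~\ref{l:model} and~\ref{l:stability}, and let $\cU$ be given by Lemma~\ref{l:realization} for a small enough $\varepsilon$. Then, for all $f\in\cU$, the box $Q_{e_0}$ follows the infinite path
\[
\Omega=e_0\,\omega(e_0)\,\omega^2(e_0)\cdots,
\]
and every open bidisk $W\subset Q_{e_0}$ lies in a non-trivial wandering Fatou component. Moreover, for each $k\ge0$ there is an attracting cycle that follows $\omega^k(\Gamma)$ periodically, and these cycles are distinct.
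\end{theorem}

\begin{proof}[Proof (assuming the three lemmas)]
Take a small invariant neighborhood $\mathcal B$, and take $\varepsilon$ such that $\mathcal B$ contains the ball of radius $\varepsilon$.

Let $\Omega_0=e_0$ and $\Omega_{k+1}=e_0\,\omega(\Omega_k)$. These are prefixes of $\Omega$. We claim that $Q_{e_0}$ follows $\Omega_k$ under $F^X$ for all $X\in\mathcal B$. This is clear for $k=0$. If it holds for $k$, we apply it to $\cR X$ and find that $\psi^X(Q_{e_0})$ follows $\omega(\Omega_k)$ under $F^X$. By (a), $F^X_{e_0}(Q_{e_0})\subset\psi^X(Q_{e_0})$. The claim follows.

For a path $\gamma$, let $\Delta(\gamma)$ be the sum of $\log|\det L_e|$ along $\gamma$. By \eqref{eq:selfsimilar}, $\Delta(\omega(\gamma))=\Delta(\gamma)$. Hence $\Delta(\Omega_k)=2(k+1)\log|\theta|$, while $\Omega_k$ has length at least $2^k$. The partial sums of an eventually periodic sequence either are bounded or grow linearly. So, by (c), the sequence of states along $\Omega$ is not eventually periodic.

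Let $f\in\cU$. Then $W\subset\Int\cK$. By Proposition~\ref{p:fatou}, $f^{\circ n}(W)$ lies in a Fatou component $U_n\subset V$, and $f(U_n)\subset U_{n+1}$. Being connected, $U_n$ lies in a single set $C_q$, where $q$ is the $n$-th state of $\Omega$. If two of the $U_n$ were equal, or if an orbit in $U_0$ converged to a cycle, the sequence of states would be eventually periodic. Thus $U_0$ is a non-trivial wandering component.

For $X\in\mathcal B$, the map $F^X_\Gamma$ is a contraction of $Z$, by (b), and so it has an attracting fixed point. Apply this to $\cR^kX$ and use \eqref{eq:renorm} $k$ times. We obtain an attracting cycle of $F^X$ that follows $\omega^k(\Gamma)$ periodically. For small $X$ we have $|\det DF^X_e|=|\det L_e|$. So the mean of $\log|\det Df|$ on this cycle is $2\log|\theta|$ divided by the length of $\omega^k(\Gamma)$. These numbers are distinct.
\end{proof}

Corollary~\ref{cor:B} follows by taking $K=\C_p$ and $K_0=\Q$. Indeed, $\cU$ then contains every map whose vector of integer coefficients lies in a suitable primitive class modulo a power of $p$. Such a class has positive density.

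\section{Self-similarity}\label{s:model}

This section is devoted to the proof of Lemma~\ref{l:model}. The system will be a machine that reads an instruction from the position of $y$ and applies to $(x,y)$ the affine map named by that instruction. For each piece we write a program, that is, a sequence of instructions, which reproduces the piece at scale $\theta$. All parameters lie in $K_0$, and their values are fixed in Section~\ref{s:parameters}.

\subsection{Letters and words}\label{s:letters}
An instruction is a \emph{letter} $g$, to which we attach an affine map $z\mapsto\lambda_gz+b_g$ of $K^2$. There are three kinds of letters.

The \emph{linear letters} have $b_g=0$, and we name them by their matrices. They are the involutions
\[
\sigma=-I,\qquad r=\diag(1,-1),\qquad s:(x,y)\mapsto(y,x),
\]
the matrices
\[
h=2I,\qquad A=\diag(\theta^{-1},-1),\qquad B=\diag(2,-1),\qquad \mu_c=-I+\theta\diag(c),
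\]
and their inverses $\bar h,\bar A,\bar B,\bar\mu_c$. Here $c$ runs over a finite indexed family $\cC$ of vectors, specified below. For an involution we put $\bar g=g$.

The \emph{translation letters} have $\lambda_g=I$. One is $t_0$, with $b_{t_0}=(1,1)$. The others are the \emph{markers}
\[
t^\nu_{\beta,l,i},\qquad \nu\in\{\mathrm v,\mathrm f\},\quad 0\le\beta<\beta_0,\quad 1\le l\le3,\quad 1\le i\le m .
\]
A marker is \emph{vertical} if $\nu=\mathrm v$, and then the first coordinate of its vector is $0$. It is \emph{free} if $\nu=\mathrm f$. The remaining coordinates of the marker vectors are parameters.

Finally, there are three \emph{special letters} $\ast,\circ,\bullet$, whose maps are given in Section~\ref{s:system}.

The number $\beta_0$ will be an absolute constant, and $\cC$ will have one member for each marker and twelve more. So the number of letters is $O(m)$. We fix $m\ge9$ large enough that there is an injection $g\mapsto(i_1(g),i_2(g))$ from the letters to $\{1,\dots,m\}^2$. Put
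\[
t_g=t^{\mathrm v}_{0,1,i_1(g)},\qquad t_g'=t^{\mathrm v}_{0,2,i_2(g)},\qquad z_g=(0,y_g)=b_{t_g}+b_{t'_g}.
\]

Words are executed from left to right. An \emph{assignment} replaces each vector $b_g$ by an arbitrary vector $a_g$, subject only to $a_\sigma=0$. The next lemma is the source of the cancellations.

\begin{lemma}\label{l:balanced}
For each linear letter $g$ and each $c\in\cC$ there are words $[g]$ and $\langle c\rangle$, of absolutely bounded length, which act under every assignment as
\[
[g]:z\mapsto\lambda_gz,\qquad \langle c\rangle:z\mapsto z+\theta\diag(c)\,a_{t_0}.
\]
The word $[g]$ involves only $g,\bar g,\sigma,h,\bar h$. If $g\in\{A,\bar A,B,\bar B\}$, then $g$ and $\bar g$ alternate in $[g]$, beginning and ending with $g$. The word $\langle c\rangle$ involves only $t_0,\mu_c,\bar\mu_c,\sigma,h,\bar h$.
\end{lemma}

\begin{proof}
If a word $p$ is a translation by $v$, then $p^-=\sigma p\sigma$ translates by $-v$, and $h\,p\,\bar h\,(h\bar h)^-$ translates by $v/2$. The words $\bar gg$ and $\sigma\bar g\sigma g$ translate by $a_g+\lambda_ga_{\bar g}$ and $a_g-\lambda_ga_{\bar g}$, respectively. Therefore
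\[
p_g=h\,\bar gg\,\sigma\bar g\sigma g\,\bar h\,(h\bar h)^-
\]
translates by $a_g$. For $g\in\{\sigma,r,s,h,A,B,\mu_c\}$ take $[g]=g\,p_g^-$ and, if $\bar g\neq g$, take $[\bar g]=p_g\,(\bar gg)^-\,\bar g$. Finally, $\langle c\rangle=t_0[\bar\mu_c]\,t_0[\mu_c]$ translates by $(I+\mu_c)a_{t_0}$.
\end{proof}

\subsection{The system}\label{s:system}
There is a state $\D$, and one state for each letter. The pieces depend on radii $\rho\le R\le\Phi$ and on nine \emph{flags} $\xi_1,\dots,\xi_9$ with
\begin{equation}\label{eq:flags}
\xi_4=0,\qquad \xi_2=\xi_1+\xi_3,\qquad R<|\xi_k-\xi_l|\le\Phi\quad(k\ne l).
\end{equation}
Put $\phi=(\xi_1,0)$ and
\[
(\gamma_1,\dots,\gamma_4)=(1,-1,-1,1),\qquad(\gamma_5,\dots,\gamma_9)=(1,1,-\tfrac12,-1,1).
\]
The maps required for self-similarity all take values in the plane of $\D$. They are
\[
\psi_\D(z)=\phi+\theta z,\qquad\psi_g(z)=\phi+z_g+\theta sz .
\]
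The special letters act by
\[
\ast:(x,y)\mapsto(x+\xi_5-\xi_1,\,y/\theta),\qquad\circ:z\mapsto z_\circ+\theta sz,\qquad\bullet:z\mapsto(0,j_\bullet)+\theta z,
\]
where $j_\bullet$ is a parameter.

\subsubsection*{Address pieces}
We will specify a finite set of \emph{addresses} $j$, pairwise disjoint disks $\overline D(j,\rho_j)\subset\overline D(0,R)$, and a letter $g(j)$ for each address. The piece $Y_j$ goes from $\D$ to the state $g(j)$. Its box is $\overline D(0,\Phi)\times\overline D(j,\rho_j)$ and its map is
\[
(x,y)\mapsto(x,2j-y).
\]

\subsubsection*{Flag pieces}
For each letter $g$ and $1\le k\le9$, the piece $T_{g,k}$ goes from the state $g$ to $\D$. Its box is $\overline D(\xi_k,R)\times\overline D(0,R)$, with two exceptions: for $T_{A,4}$ the first radius is $|\theta|R$, and for $T_{\ast,4}$ the second radius is $|\theta|R$. The maps are
\begin{align*}
T_{g,k}&:(\xi_k+\gamma_kx,\,y)\mapsto(\xi_{k+1}+\gamma_{k+1}x,\,y)\qquad(k\ne4,9),\\
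T_{g,4}&:z\mapsto\phi+\lambda_gz+b_g,\\
T_{g,9}&:(\xi_9+x,\,y)\mapsto\phi+z_g+(\theta y,\,x).
\end{align*}

Let $g=g(j)$, and let $z=(x,y)\in Q_{T_{g,4}}$ with $y\in\overline D(j,\rho_j)$. The point $\phi+z$ follows the \emph{ordinary round}
\[
Y_j\,T_{g,1}\,Y_j\,T_{g,2}\,Y_j\,T_{g,3}\,Y_j\,T_{g,4}
\]
and arrives at $\phi+\lambda_gz+b_g$. In this way the system executes the letter stored at the address $j$. The other flags are used in the \emph{test round} $Y_j\,T_{g,5}\,Y_j\,T_{g,6}\cdots Y_j\,T_{g,9}$.

Write the map of a flag piece $T$ as $L_Tz+\tau_T$. Let $\cC$ consist of the marker vectors, the seven vectors $\tau_{T_{g,k}}$ with $k\ne4,9$ (which do not depend on $g$), and
\[
\phi,\quad(\xi_5,0),\quad(0,-\xi_9),\quad(1,1),\quad(0,j_\bullet).
\]
Then each $\tau_T$ is a sum of at most four members of $\cC$. We fix such a decomposition.

\subsection{Programs}\label{s:programs}
Let $T=T_{g,k}$. The matrix $L_Ts$ is the linear part of the word $\kappa_T$ given in the following table.
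\[
\begin{array}{l|l}
T&\kappa_T\\\hline
T_{g,k},\ k\ne4,9,\ \text{with }\gamma_{k+1}/\gamma_k=1,\ -1,\ 2,\ -\frac12& s,\quad sr\sigma,\quad sBr,\quad s\bar B\sigma\\
T_{g,4},\ g\text{ a linear letter}& sg\\
T_{g,4},\ g\text{ a translation letter}& s\\
T_{\ast,4}& Ars\\
T_{g,9}&\bar Ar\\
T_{\circ,4},\quad T_{\bullet,4}&\bar Ars\bar Ars,\quad\bar Ars\bar Ar
\end{array}
\]
The \emph{blocks} of $T$ are, in this order: the empty word; the words $[g']$ for the successive letters $g'$ of $\kappa_T$; and the words $\langle c\rangle$ for the summands $c$ of $\tau_T$.

The concatenation of the blocks has the desired effect, but it cannot yet be stored, since it would need different letters at the same address. We pad it with markers to separate the addresses without changing the effect.

Given a block $w$, form $\bar w$ by deleting $t_0$, reversing the order, and inverting each letter. Let $v=w\bar w\sigma$, and let $\ell$ be its length. The linear part of $v$ is $-I$, so $vv$ is the identity under every assignment. Thus the \emph{segment} $vvw$ acts as $w$. Any $\ell$ consecutive letters of the segment form a cyclic shift of $v$, and so have linear part $-I$. Number the gaps of the segment, including its two ends, by $0,\dots,n$. For each $0\le i\le n-\ell$, introduce a \emph{bracket} that opens in gap $i$ and closes in gap $i+\ell$. Since $n\ge2\ell$, every gap contains an end of a bracket.

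Concatenate the segments, identifying the last gap of each with the first gap of the next. Number the brackets $\beta=0,1,\dots$ in order of opening. Their number is bounded by an absolute constant, which is our $\beta_0$. At both ends of the bracket $\beta$ insert the word
\[
t^\nu_{\beta,1,i_1(g)}\;t^\nu_{\beta,2,i_2(g)}\;t^\nu_{\beta,3,k},
\]
where $\nu=\mathrm f$ in the segment of a block $[s]$ and $\nu=\mathrm v$ in all other segments. When a gap contains both an opening and a closing, put the opening first. The resulting word $w_T$ is the \emph{program} of $T$. It begins with $t_g\,t_g'\,t^{\mathrm v}_{0,3,k}$.

The two occurrences of a marker are separated by a word with linear part $-I$, so they cancel. Hence, under every assignment,
\begin{equation}\label{eq:program}
w_T:z\mapsto L_Tsz+\theta\diag(\tau_T)\,a_{t_0}.
\end{equation}

Now let $\pi$ be a proper prefix of a program, of length at least $2$. Let $z_\pi$ be the image of $0$ under $\pi$, for the original vectors $b_g$. Call a marker \emph{open} if it occurs exactly once in $\pi$. Suppose that the letter following $\pi$ is $A$ or $\bar A$. Then $t_0$ has not yet occurred, and the open markers are vertical and have been followed only by diagonal letters. So the first coordinate of $z_\pi$ is zero. It follows that, for every $\pi$,
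\[
z_\pi=(x_\pi,y_\pi)+O(\theta)\qquad\text{as }\theta\to0,
\]
where $x_\pi$ and $y_\pi$ are affine functions of the marker parameters. These functions do not depend on $\cC$, because $\mu_c\to-I$.

\begin{lemma}\label{l:addresses}
The function $y_\pi$ is not constant. Suppose that $y_\pi=y_{\pi'}$ as functions. Then either $\pi=\pi'$, or both prefixes have length greater than $2$ and are followed in their programs by the same letter.
\end{lemma}

\begin{proof}
The function $y_\pi$ involves exactly one parameter of each open marker, and no other parameter. Indeed, all linear parts are monomial, and the letter $s$ never occurs while a vertical marker is open. At least one marker is open, so $y_\pi$ is not constant. Also, $\pi$ and $\pi'$ have the same set $O$ of open markers.

Each bracket opens before the preceding one closes. So $O$ contains the three markers of some bracket, except in two cases. In the first, $\pi=t_gt_g'$ and $O$ consists of the first two markers of a bracket. In the second, the last bracket is being closed and $O$ consists of its last one or two markers. The set $O$ tells us which case occurs. It determines $\pi$ in the first case, and the next letter in the second.

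Otherwise $O$ determines $g$ and $k$, so $\pi$ and $\pi'$ are prefixes of the same program. Markers close in the order in which they open. Hence $\pi$ and $\pi'$ contain the same number of occurrences of markers. Every gap contains markers, so the two prefixes are equal or differ by a single letter that is not a marker. The latter is impossible, because each such letter changes $y_\pi$. The letter $t_0$ adds $1$. The letter $s$ replaces each parameter by the other parameter of the same free marker. Every other letter multiplies $y_\pi$ by $-1$, $2$ or $1/2$.
\end{proof}

\subsection{Choice of parameters}\label{s:parameters}
Since $K_0$ is infinite, we can choose the marker parameters so that distinct functions $y_\pi$ take distinct non-zero values. Choose $j_\bullet\ne0$ different from all of them. Let $\rho$ be smaller than the mutual distances between these values, $j_\bullet$ and $0$. Let $R\geq\rho$ be larger than all $|x_\pi|$, all $|y_\pi|$, and $|j_\bullet|$. Then choose the flags and $\Phi$ so that \eqref{eq:flags} holds. For instance, take $\xi_1=\xi$, $\xi_3=\xi^2$, and $\xi_k=\xi^k$ for $k\ge5$, with $|\xi|$ large.

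The ratio $\theta$ is chosen last, and small. From here on, constants implicit in $O(\cdot)$ and $\asymp$ do not depend on $\theta$.

The addresses are the following.
\begin{itemize}
\item The values $y_\pi$ for $\pi$ of length greater than $2$. The radius is $\rho$, and the letter is the one following $\pi$. This is well defined by Lemma~\ref{l:addresses}.
\item The points $y_g+\theta\xi_k$, with radius $|\theta|R$ and letter $t^{\mathrm v}_{0,3,k}$.
\item The points $0$ and $j_\bullet$, with radius $\rho$ and letters $\ast$ and $\bullet$.
\end{itemize}
The disks are pairwise disjoint for small $\theta$. The system is now completely defined.

\begin{proof}[Proof of Lemma~\ref{l:model}]
Let $T=T_{g,k}$ and $z\in Q_T$. Then $\psi_g(z)=\phi+z_g+\theta sz$, where $z_g$ is the image of $0$ under the first two letters of $w_T$. We claim that the system executes the remaining letters of $w_T$, by ordinary rounds.

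The second coordinate of $\psi_g(z)$ lies in $\overline D(y_g+\theta\xi_k,|\theta|R)$, so the first letter executed is the correct one. Suppose that we have reached the end of a longer prefix $\pi$, with linear part $\lambda_\pi$. The current point is
\[
\phi+z_\pi+\theta\lambda_\pi sz .
\]
The letters $A$ and $\bar A$ alternate within each segment. Therefore the entries of $\lambda_\pi$ are $O(1)$, unless $T$ is $T_{A,4}$ or $T_{\ast,4}$. In those two cases a factor $\theta^{-1}$ may multiply the coordinate of $z$ that is $O(\theta)$ on $Q_T$. In all cases $\theta\lambda_\pi sz=O(\theta)$, and its first coordinate is $O(\theta^2)$ if the next letter is $A$. So the point lies over the disk of the address $y_\pi$, and it meets the conditions for executing the next letter. This proves the claim.

Let $\omega(T)$ be the path just followed. By \eqref{eq:program}, the final point is $\phi+\theta(L_Tz+\tau_T)=\psi_\D(F_T(z))$, as required.

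Now let $(x,y)\in Q_{Y_j}$ and $g=g(j)$. The point $\psi_\D(x,y)$ lies over the disk of the address $0$. An ordinary round executes $\ast$ and takes it to $(\xi_5+\theta x,y)$. It then follows the test round of $j$, which reflects $y$ five times, and arrives at
\[
\phi+z_g+\theta\,(2j-y,\,x)=\psi_g(F_{Y_j}(x,y)).
\]
These two rounds form $\omega(Y_j)$. Thus the system is self-similar.

Property (a) holds with $e_0=T_{\circ,4}$. Property (b) holds with $Z=\overline D(\xi_1,\rho)\times\overline D(j_\bullet,\rho)$ and $\Gamma$ the ordinary round of $j_\bullet$. For (c), note that all address pieces have the same linear part. In a concatenation of paths $\omega(e)$, the index $k$ of a flag piece is determined by the preceding flag piece. So if the states are eventually periodic, then so are the flag pieces.
\end{proof}

\section{Stability of renormalization}\label{s:stability}

In this section we prove Lemma~\ref{l:stability} for the system just constructed. The main point is that the linear part of $\cR$ is power-bounded.

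\subsection{The centering and the linearized operator}
Let $g$ be a linear or translation letter, and suppose that $X$ is constant on the four pieces $T_{g,1},\dots,T_{g,4}$ and zero on the address pieces. An ordinary round of $g$ then executes the map $z\mapsto\lambda_gz+b_g+\epsilon_g$. The vector $\epsilon_g$ depends linearly on the four constants and does not depend on the address. For general $X$, define $\epsilon_g(X)$ by the same formula, using the values of $X$ at the centers of the four boxes. Our centering is
\[
o_\D=\tfrac12\epsilon_\sigma,\qquad o_g=\tfrac12\epsilon_\sigma+\epsilon_{t_g}+\epsilon_{t'_g}.
\]

Each occurrence of a piece $e'$ in $\omega(e)$ determines an affine map $P:Q_e\to Q_{e'}$, namely $\psi_{q(e)}$ followed by the preceding part of the path. Its linear part $DP$ is monomial. Write $P^*X=(DP)^{-1}X\circ P$. Expanding \eqref{eq:renorm} gives $\cR X=\cL X+O(\|X\|^2)$, where in this one formula the implicit constant depends on $\theta$, and
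\begin{equation}\label{eq:L}
(\cL X)_e=\sum_{\text{occurrences in }\omega(e)}P^*X_{e'}\;+\;(\text{a constant field, linear in the }o_q(X)).
\end{equation}

A \emph{shear} is a vector field $a(y)\partial_x+b(x)\partial_y$. Its two summands are its \emph{horizontal} and \emph{vertical} parts. The maps $P^*$ preserve shears. The pieces $T_{\circ,4}$ and $T_{\bullet,4}$ occur in no path $\omega(e)$, and we call them \emph{idle}. The other flag pieces are \emph{active}.

\subsection{Cancellation on address pieces}

\begin{lemma}\label{l:rounds}
Let $X$ be a shear on $Y_j$, and consider the sum of the terms $P^*X$ over the occurrences of $Y_j$ in one round.
\begin{enumerate}
\item If $X$ is horizontal, the sum is zero.
\item If $X=(b_0+b_1x)\partial_y$ and the round is ordinary, the sum is zero.
\item If $X=(b_0+b_1x)\partial_y$ and the round is the test round in $\omega(Y_j)$, the sum is $(b_0'+b_1'x)\partial_y$ with $b_0'=b_0+O(1)\,b_1$ and $b_1'=O(\theta)\,b_1$.
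\end{enumerate}
\end{lemma}

\begin{proof}
Use as coordinates $(x,y)$ those at the start of the round, with the flag subtracted. The successive occurrences of $Y_j$ are at the points $(\xi_k+\gamma_kx,\,y_k)$, where $y_k$ alternates between $y$ and $2j-y$. The field $a(y)\partial_x$ contributes $\sum\gamma_k^{-1}a(y_k)\,\partial_x$. This vanishes because
\[
\gamma_1^{-1}+\gamma_3^{-1}=\gamma_2^{-1}+\gamma_4^{-1}=\gamma_5^{-1}+\gamma_7^{-1}+\gamma_9^{-1}=\gamma_6^{-1}+\gamma_8^{-1}=0 .
\]
The field $(b_0+b_1x)\partial_y$ contributes the alternating sum of $(b_0+b_1\xi_k+b_1\gamma_kx)\,\partial_y$. For $k=1,\dots,4$ this vanishes, by \eqref{eq:flags} and the values of the $\gamma_k$. In the test round there are five terms, and $x$ is $\theta$ times the first coordinate on $Q_{Y_j}$. This gives (3).
\end{proof}

\subsection{Distortion along programs}
Call an active piece $T$ \emph{stretched} if $\kappa_T$ contains one of $A,\bar A,B,\bar B$, and \emph{strongly stretched} if it contains $A$ or $\bar A$. Address pieces are not stretched. On a stretched piece for which $\kappa_T$ contains $A$ or $B$, we use $F_T(z)$ as the coordinate. On all other pieces we use $z$. We refer to these as \emph{adapted coordinates}. A monomial matrix is \emph{conformal} if its two non-zero entries have the same absolute value.

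\begin{lemma}\label{l:distortion}
Let $T$ be active, and let $P$ correspond to an occurrence of $e'$ in $\omega(T)$. In adapted coordinates the following hold.
\begin{enumerate}
\item If $T$ is not stretched, then neither is $e'$, and $DP$ is conformal.
\item If $e'$ is stretched, then $DP$ is conformal.
\item Both non-zero entries of $DP$ are $\asymp\theta$, except when $T$ is strongly stretched and $e'$ is not stretched. In that case one of them may be $\asymp\theta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
All letters in $w_T$ other than $A,\bar A,B,\bar B$ have conformal linear part with entries $\asymp1$. So do the pieces $T_{g,1},T_{g,2},T_{g,3}$ and $Y_j$. This proves the lemma when $T$ is not stretched.

Otherwise $\kappa_T$ contains exactly one of the four letters, say $g$ or $\bar g$ with $g\in\{A,B\}$. The letters $g$ and $\bar g$ alternate in $w_T$, inside a single segment in which all letters are diagonal. If $\kappa_T$ contains $g$, the last of them is $g$, and in adapted coordinates the linear part at the end of the path is $\theta I$. If $\kappa_T$ contains $\bar g$, the first of them is $\bar g$, and the linear part at the start is $\theta s$.

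In both cases the linear part is conformal, with entries $\asymp\theta$, just after each $g$ and just before each $\bar g$. These are the places where the adapted coordinates of $T_{g,4}$ and $T_{\bar g,4}$ are taken, and no other stretched piece occurs. Everywhere else the linear part is of the same kind, or differs from such a matrix by one factor $\lambda_g^{-1}$ and conformal factors.
\end{proof}

\subsection{Power-boundedness}

\begin{proposition}\label{p:power}
If $\theta$ is small enough, $\cL$ is power-bounded.
\end{proposition}

\begin{proof}
Let $E_1\subset E$ consist of the families of shears. Define $E_1\supset E_2\supset E_3\supset E_4$ as follows. In $E_2$, $E_3$ and $E_4$, the vertical part on each address piece is affine. In addition, on each active piece the field is affine in $E_2$, constant in $E_3$, and zero in $E_4$.

These subspaces are spanned by Taylor monomials, so they are complemented. They are invariant under $\cL$, by \eqref{eq:L} and Lemma~\ref{l:rounds}. Here we use that the paths of flag pieces consist of ordinary rounds, and that the centering depends only on active pieces. By Lemma~\ref{l:triangular}, it suffices to treat the successive quotients.

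\smallskip
\emph{The quotient $E/E_1$.}
An equivalent norm is the largest Lipschitz constant of the $\partial_x$-component with respect to $x$ and of the $\partial_y$-component with respect to $y$. Since $DP$ is monomial, $P^*$ does not increase this norm. By the ultrametric inequality, neither does $\cL$.

\smallskip
\emph{The quotient $E_1/E_2$.}
For $a=\sum a_n(y-y_0)^n$ on a disk of radius $\varrho$, let $\|a\|_2=\max_{n\ge2}|a_n|\varrho^{n-2}$. This seminorm vanishes exactly on affine functions, and it does not increase under restriction. Use it, in adapted coordinates, on both parts of the field on active pieces and on the vertical part on address pieces. This gives a norm on the quotient.

If $DP=\diag(\alpha,\alpha')$, then $P^*$ multiplies this seminorm by at most $|\alpha'^2/\alpha|$ on horizontal parts, and by at most $|\alpha^2/\alpha'|$ on vertical parts. The antidiagonal case is symmetric. By Lemma~\ref{l:distortion}, the factors in the path of an active piece are $O(\theta)$. The only exception is the contribution of pieces that are not stretched to strongly stretched pieces, where the factors are $O(1)$.

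In $\omega(Y_j)$ each $DP$ is diagonal, with $\alpha\asymp\theta$ and with $\alpha'\asymp\theta$ or $\alpha'\asymp1$. Only vertical parts matter on $Y_j$, and for these the factor is $O(\theta)$.

Give the strongly stretched pieces the weight $|\theta|^{1/2}$. In the weighted norm, $\cL$ has norm $O(|\theta|^{1/2})$, which is less than $1$.

\smallskip
\emph{The quotient $E_2/E_3$.}
Its elements are the linear shears on active pieces. A conformal $DP$ preserves the size of their coefficients. By (1) and (2) of Lemma~\ref{l:distortion}, the operator is block triangular for the splitting into stretched and non-stretched pieces, and both diagonal blocks have norm at most $1$.

\smallskip
\emph{The quotient $E_3/E_4$.}
Represent a class by a family that is constant on active pieces and zero elsewhere. Move the origin to $o_\D$. Each letter $g$ in a program is then executed as $z\mapsto\lambda_gz+a_g$, with
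\[
a_g=b_g+\epsilon_g+(\lambda_g-I)\,o_\D .
\]
We have $a_\sigma=0$, so this is an assignment. Moreover, $\psi_g^X(0)$ is exactly the point reached from the new origin after the letters $t_gt_g'$. By \eqref{eq:program}, for every active piece $T$,
\[
F_T^{\cR X}(z)=L_Tz+\tau_T+\diag(\tau_T)\,\epsilon_{t_0}(X).
\]
So, on this quotient, $\cL X$ depends only on $\epsilon_{t_0}(X)$.

Let us compute $\epsilon_{t_0}(\cL X)$. Let $M_k$ be the linear part of the portion of an ordinary round of $t_0$ that follows $T_{t_0,k}$. It is diagonal. The constants of the four reflections cancel, and the whole round is the translation by $(1,1)$. Hence $\sum_kM_k\tau_{T_{t_0,k}}=(1,1)$, and
\[
\epsilon_{t_0}(\cL X)=\sum_{k=1}^4M_k\diag(\tau_{T_{t_0,k}})\,\epsilon_{t_0}(X)=\epsilon_{t_0}(X).
\]
Therefore $\cL^2=\cL$ on this quotient.

\smallskip
\emph{The subspace $E_4$.}
The operator kills the fields on idle pieces and, by Lemma~\ref{l:rounds}, the horizontal shears on address pieces. On the affine vertical shears of each $Y_j$ it acts by a triangular matrix with diagonal entries $1$ and $O(\theta)$.
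\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:stability}]
By Proposition~\ref{p:power}, $\|X\|_*=\sup_{n\ge0}\|\cL^nX\|$ is an equivalent ultrametric norm on $E$, and $\|\cL X\|_*\le\|X\|_*$. Hence there is a constant $C$ such that, for small $X$,
\[
\|\cR X\|_*\le\max\{\|X\|_*,\ C\|X\|_*^2\}.
\]
So every sufficiently small ball of this norm is invariant.
\end{proof}

\section{Realization Lemma}\label{s:realization}

We approximate the system by a polynomial map. We then add terms of high degree that are negligible on the boxes and push everything far from them towards the line at infinity.

\begin{proof}[Proof of Lemma~\ref{l:realization}]
Let $n$ be the number of states, and let $\Phi\ge1$ bound the coordinates on all boxes. Choose distinct elements $x^0_q\in K_0$, and choose $\eta\in K_0$ of large absolute value. Place the origin of the state $q$ at $(x_q,0)$, where $x_q=\eta^2x_q^0$. Put
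\[
\Pi(x)=\eta^{1-2n}\prod_q(x-x_q),\qquad\nu(x,y)=\max\{|\Pi(x)|,\,|y/\eta|^n\}.
\]
On each disk $\overline D(x_q,\Phi)$ we have $|\Pi|=O(|\eta|^{-1})$. The set $\{|\Pi|\le2\}$ lies in the union of closed disks $D_q$, centered at the $x_q$, of radius $O(|\eta|)$. Fix $\eta$ so large that the disks $D_q$ are pairwise disjoint, that $|\Pi|<1$ on each $\overline D(x_q,\Phi)$, and that $\nu<1$ on the boxes. Let
\[
V=\{\nu<2\},\qquad C_q=\{\nu\le2,\ x\in D_q\}.
\]
Take $R_1\ge1$ larger than the norm of every point of $\bigcup C_q$. Let $N$ be the complement in $\P^2_{an}$ of the open bidisk of radius $R_1$ centered at the origin.

In each state, the boxes have disjoint projections to one axis. By Lemma~\ref{l:runge}, there is a polynomial map $P_q$ over $K_0$ that approximates $F$ on these boxes as closely as we wish. Apply the same lemma to the disks $\overline D(x_q,\Phi)$. We obtain a polynomial map $P=\sum\chi_q(x)P_q$ over $K_0$ that approximates $F$ on all boxes as closely as we wish.

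Fix a state $q_0$. Write $d=nk+l$ with $0\le l<n$, and put
\[
H_d=\big((x-x_{q_0})^l\,\Pi(x)^k,\ (y/\eta)^d\big),\qquad f_d=P+H_d .
\]
As $d\to\infty$, $H_d$ tends to $0$ uniformly on the boxes. For $d>\deg P$, the terms of top degree of $f_d$ are non-zero multiples of $x^d$ and $y^d$. So $f_d$ extends to an element of $\End_d$ that preserves the line at infinity.

Outside $V$ we have $\|H_d\|\ge\nu^k$, because $|\Pi(x)|\ge2$ forces $|x-x_{q_0}|\ge1$. Outside $V$ we also have $\|P\|\le C\nu^{k_0}$, with $C$ and $k_0$ independent of $d$. For large $d$ it follows that $\|f_d\|\ge2^k\geq R_1$ outside $V$. That is, $f_d(\P^2_{an}\setminus V)\subset N$.

It remains to check that these properties persist. Let $G=(G_0,G_1,G_2)$ be a homogeneous lift of $f_d$, where $G_0=0$ defines the preimage of the line at infinity. There is $c>0$ with $\|G(\zeta)\|\ge c\|\zeta\|^d$ for all $\zeta$. The condition $f_d(\zeta)\in N$ reads
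\[
R_1|G_0(\zeta)|\le\max\{|G_1(\zeta)|,|G_2(\zeta)|\}.
\]
By the ultrametric inequality, it is unaffected by changes of size less than $c/R_1$ in the coefficients of $G$. Finally, any endomorphism close enough to $f_d$ is analytic on the boxes and uniformly close to $f_d$ there. So a small neighborhood $\cU$ of $f_d$ has all the required properties.
\end{proof}

\end{document}
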